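\documentclass[a4paper,10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.2cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Hb}{\mathbb H}
\newcommand{\Lb}{\mathbb L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cM}{\mathcal M}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\ii}{\mathrm i}
\newcommand{\dd}{\mathrm d}
\newcommand{\id}{\mathrm{id}}
\newcommand{\eps}{\varepsilon}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
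\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Det}{Det}
\DeclareMathOperator{\diag}{diag}

\title{Bands, edges and cusps for the Schwinger--Dyson equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider bounded self-adjoint tuples $X=(X_1,\dots,X_d)$ that solve the Schwinger--Dyson equation
\[ \tau\big(\xi_i(X)p(X)\big)=\tau\otimes\tau\big(\partial_ip(X)\big) \]
with convergent noncommutative power series $\xi_i$. Under a compactness condition we prove that the distribution of every self-adjoint matrix of polynomials in $X$ consists of finitely many atoms and finitely many bands. The density is analytic off a finite set and has convergent Puiseux expansions at the remaining points. The mass near a point of the support never decays faster than at a square root edge. At energies where a linearization of the polynomial is irreducible, the only singularities are square root edges and cubic root cusps. The condition holds for all multi-matrix models with convex polynomial potential, at arbitrary coupling, and for $q$-Gaussian tuples for all $-1<q<1$. Thus the classification of Alt, Erd\H os and Kr\"uger, and the finite band theorem of Deift, Kriecherbauer and McLaughlin, extend to interacting systems of several matrices.
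\end{abstract}

\tableofcontents

\section{Introduction}

The local eigenvalue statistics of a large random matrix depend on the shape of its limiting density. It is therefore a basic problem to find out which shapes can occur. The answer is known in two classical settings.

The resolvent of a matrix with weakly dependent entries is governed by the \emph{Dyson equation}
\begin{equation}\label{eq:dyson0}
-m(z)^{-1}=z-a+S[m(z)],\qquad \im m(z)>0,
\end{equation}
with a linear, positivity-preserving self-energy $S$. Alt, Erd\H os and Kr\"uger \cite{AEK}, extending the commutative theory of \cite{AjEK}, analysed \eqref{eq:dyson0} when $S$ is flat, i.e., comparable to the trace, and $m$ is bounded. They proved that the density lives on finitely many bands and is analytic where it is positive. It vanishes either like a square root, at an edge, or like a cubic root, at a cusp. The second setting is a single matrix with law proportional to $e^{-N\Tr V}$. For analytic $V$, Deift, Kriecherbauer and McLaughlin \cite{DKM} showed that there are finitely many bands and that the density is piecewise analytic. The introduction of \cite{AEK} contrasts the two theories and suggests that its own mechanism should govern Dyson-type equations in general.

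We take up this question for the \emph{multi-matrix models}
\begin{equation}\label{eq:gibbs}
Z_N^{-1}\exp\big(-N\Tr V(X^N_1,\dots,X^N_d)\big)\,\dd X_1^N\cdots \dd X_d^N,
\end{equation}
where the $X_i^N$ are Hermitian $N\times N$ matrices and $V$ is a self-adjoint noncommutative polynomial. The observables are the self-adjoint matrices $P$ of polynomials in $X^N$. Quadratic $V$ and linear $P$ lead to \eqref{eq:dyson0}, and $d=1$ is the setting of \cite{DKM}. A large $N$ limit $X$ of \eqref{eq:gibbs} solves the \emph{Schwinger--Dyson equation}
\begin{equation}\label{eq:SD}
\tau\big(\xi_i(X)p(X)\big)=\tau\otimes\tau\big(\partial_ip(X)\big),\qquad i=1,\dots,d,
\end{equation}
for all polynomials $p$, where $\xi_i=\mathcal D_iV$ is the cyclic derivative of $V$. The $q$-Gaussian tuples \cite{BKS}, which describe independent double-scaled SYK Hamiltonians \cite{PS}, solve \eqref{eq:SD} with power series $\xi_i$ \cite{MS}. In general the $X_i$ are not free, and \eqref{eq:SD} is an infinite hierarchy that does not close on the resolvent of $P$.

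For free semicircular variables, the Stieltjes transform of $P$ is algebraic \cite{SS,And}. Edges of quadratic polynomials were analysed in \cite{FKN}, the local spectrum of polynomials in Wigner matrices in \cite{EKN,Bulk}, and Dyson equations without flatness in \cite{HSX,Kar}. Much less is known without freeness. Polynomials in solutions of \eqref{eq:SD} have no atoms \cite{CS,MSW} and have H\"older continuous distribution functions \cite{BM}. For suitably convex potentials their support is connected \cite{GS09}. Transport maps \cite{GS14,JNP} express $X$ as a non-polynomial function of semicircular variables, to which algebraicity does not apply. At small coupling, Figalli and Guionnet \cite{FG} used transport to obtain the local statistics of the individual matrices. These results do not determine the shape of the density of a general polynomial.

In this paper we prove both structure theorems for all polynomial observables of any solution of \eqref{eq:SD} that satisfies a compactness condition. For one matrix this condition excludes exactly the densities that vanish faster than a square root. We verify it for all convex potentials and for all $q\in(-1,1)$. The main new point is a substitute for algebraicity: the matrix-valued Stieltjes transform of $X$ is \emph{globally subanalytic}, although it is not given by any explicit finite system of equations.

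Several ingredients have antecedents. We first run the free heat flow backwards. An approximate reverse heat flow was used for Wigner matrices in \cite{EPRSY}, and we work in the power series algebras of \cite{GS14}. Lemma~\ref{lem:L2} extends to non-free tuples a theorem of Miyagawa \cite{Miy} on semicircular variables. The rescaling in Lemma~\ref{lem:scaling} is in the spirit of operator scaling \cite{GGOW}, whose relation to determinants and to the Dyson equation appears in \cite{MaiS,Kar}. Compactness of the resolvent of the free Laplacian under strictly positive curvature is due to Diez \cite{Diez}. In Section~\ref{sec:examples} we adapt his Bochner argument to vanishing curvature. The Perron--Frobenius analysis of the unstable direction follows \cite{AjEK,AEK}.

We do not treat local eigenvalue statistics. We also do not decide whether the number of bands remains finite for $d\ge2$ when the compactness condition fails.

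\section{Main results}

Let $\cM$ be a von Neumann algebra with a faithful normal tracial state $\tau$, generated by a self-adjoint tuple $X=(X_1,\dots,X_d)$. We write $L^2=L^2(\cM,\tau)$. On $M_K(\cM)$ we use $\E=\id\otimes\tau$ and $\|x\|_2^2=\Tr\E[x^*x]$. The upper half-plane is $\Hb$.

Let $\cP=\C\langle x_1,\dots,x_d\rangle$, and let $\cP_r$ be its completion in the norm $\|\sum_wc_ww\|_r=\sum_w|c_w|r^{|w|}$. On a word $w$, the free difference quotient and the cyclic derivative are
\[ \partial_iw=\sum_{w=ax_ib}a\otimes b,\qquad \mathcal D_iw=\sum_{w=ax_ib}ba . \]
We write $(a\otimes b)\#h=ahb$ and $(a\otimes b)\#(c\otimes e)=ac\otimes eb$. The projective tensor norm on $L^2\otimes L^2$ is denoted by $\|\cdot\|_\wedge$. It dominates the Hilbert space norm.

\begin{definition}\label{def:regular}
The tuple $X$ is \emph{analytic} if \eqref{eq:SD} holds for all $p\in\cP$ with some $\xi_i\in\cP_r$, where $r>\max_i\|X_i\|$. It is \emph{regular} if the set
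\begin{equation}\label{eq:regular}
\Big\{p(X):\ p\in\cP,\ \ \|p(X)\|_2+\sum_i\|\partial_ip(X)\|_\wedge\le1\Big\}
\end{equation}
is relatively compact in $L^2$.
\end{definition}

We call $V=V^*\in\cP$ \emph{convex} if $\Tr V$ is a convex function of $d$ Hermitian matrices of any size.

\begin{theorem}[Regular tuples]\label{thm:examples}
The following tuples are analytic and regular.
\begin{enumerate}
\item[(i)] Every bounded solution of \eqref{eq:SD} with $\xi_i=\mathcal D_iV$ and $V$ convex.
\item[(ii)] The $q$-Gaussian tuple, for every $d$ and every $-1<q<1$.
\end{enumerate}
\end{theorem}

If $V-c\sum_ix_i^2$ is convex for some $c>0$, then every limit point of the joint distribution of the matrices \eqref{eq:gibbs} is a bounded solution of \eqref{eq:SD} \cite{GM}, \cite[Section~6.5]{Gui}. It is therefore covered by (i).

For $P=P^*\in M_n(\cP)$, let $\mu$ be the spectral distribution of $P(X)$ with respect to $n^{-1}\Tr\otimes\tau$.

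\begin{theorem}[Band structure]\label{thm:bands}
Let $X$ be analytic and regular, and let $P=P^*\in M_n(\cP)$.
\begin{enumerate}
\item[(i)] There is a finite set $\Sigma\subset\R$ such that $\mu$ is the sum of a measure on $\Sigma$ and a measure with a density $\rho$. On each component of $\R\setminus\Sigma$, the density either vanishes identically or is positive and real-analytic. The size of $\Sigma$ is bounded in terms of $X$, $n$ and $\deg P$.
\item[(ii)] For each $E\in\R$ and each choice of sign, either $\rho(E\pm\eps)=0$ for all small $\eps>0$, or there is a convergent expansion
\[ \rho(E\pm\eps)=\eps^{\alpha}\sum_{j\ge0}c_j\eps^{j/k},\qquad c_0>0,\quad k\in\mathbb N,\quad \alpha\in\mathbb Q\cap(-1,\infty). \]
\item[(iii)] For each $E\in\supp\mu$ there is $c>0$ such that $\mu([E-\eps,E+\eps])\ge c\,\eps^{3/2}$ for all $\eps\le1$.
\end{enumerate}
\end{theorem}

For nonconstant scalar $P$ there are no atoms \cite{CS,MSW}, so $\mu$ is absolutely continuous. The method also applies to non-self-adjoint polynomials. For related results on free circular variables see \cite{CKMYZ}.

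\begin{corollary}[Brown measure]\label{cor:brown}
Let $X$ be analytic and regular, and let $P\in M_n(\cP)$. Outside a closed set consisting of finitely many points and analytic arcs, the Brown measure of $P(X)$ has a real-analytic density.
\end{corollary}

To identify the exponents we linearize. A \emph{pencil} is a square matrix $B_0+\sum_{i\ge1}B_ix_i$ with $B_i\in M_K(\C)$. A \emph{linearization} of $P=P^*\in M_n(\cP)$ is a self-adjoint pencil
\begin{equation}\label{eq:lin}
L=\begin{pmatrix}L_{11}&L_{12}\\L_{21}&L_{22}\end{pmatrix}\qquad\text{with}\qquad P=L_{11}-L_{12}L_{22}^{-1}L_{21},
\end{equation}
where the block $L_{22}$ is invertible over $\cP$ and may be empty. We set $J=\diag(1_n,0)$.

\begin{definition}
A pencil is \emph{irreducible} if it is not constant and $\dim\sum_{i=0}^dB_iU>\dim U$ for every subspace $0\ne U\ne\C^K$. An energy $E\in\R$ is \emph{ordinary} for $P$ if $L-EJ$ is irreducible for some linearization $L$ of $P$.
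\end{definition}

\begin{lemma}\label{lem:ordinary}
Let $p=p^*\in\cP$ be nonconstant and $E\in\R$. If $p-E$ is not a product of two nonconstant polynomials, then $E$ is ordinary for $p$.
\end{lemma}

The proof is in Appendix~\ref{app:lin}.

\begin{theorem}[Edges and cusps]\label{thm:shape}
Let $X$ be analytic and regular, let $P=P^*\in M_n(\cP)$, and let $E\in\supp\mu$ be ordinary. Then $\mu$ has a continuous density near $E$, and exactly one of the following holds.
\begin{description}
\item[Bulk:] $\rho$ is positive and real-analytic near $E$.
\item[Edge:] For one choice of sign and small $\eps\ge0$ we have $\rho(E\mp\eps)=0$ and $\rho(E\pm\eps)=\eps^{1/2}h(\eps)$, where $h$ is analytic at $0$ and $h(0)>0$.
\item[Cusp:] $\rho(E+\eps)=c|\eps|^{1/3}+O(|\eps|^{2/3})$ as $\eps\to0$, with $c>0$.
\end{description}
\end{theorem}

\subsection{Examples}

\emph{Potentials.} Theorem~\ref{thm:examples} covers $V=\sum_ix_i^2+g(\sum_ix_i^2)^2$ for all $g\ge0$. It also covers any sum of convex one-variable polynomials evaluated at real linear combinations of the $x_i$.

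\emph{Polynomials.} If the top degree part of $p\in\cP$ does not factor, then neither does $p-E$. All energies are then ordinary, and Theorem~\ref{thm:shape} describes the density on the whole real line. This applies to $x_1$, to $x_1x_2+x_2x_1$, to $\ii[x_1,x_2]$ and, for $d\ge2$, to a generic self-adjoint polynomial of any degree. If $p$ is not a one-variable polynomial of degree at least two in another element of $\cP$, then all but finitely many energies are ordinary by \cite{Vol}. Other exponents do occur at non-ordinary energies, for instance $-3/4$ for $x_1^4$ in a semicircular variable.

\emph{One matrix.} If $d=1$ and $V$ is a polynomial, then $X_1$ has density $\sqrt{Q_+}/2\pi$ for a polynomial $Q$. Suppose that all zeros of $Q$ in the support are simple. Then the density is comparable to a semicircle on each band, and regularity follows from the semicircular case. Otherwise Theorem~\ref{thm:bands}(iii) fails, so $X$ is not regular. Our condition thus generalizes the notion of a regular density from \cite{DKM}, and it cannot be omitted.

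\subsection{Main ideas of the proofs}

An analytic tuple has the law of $Y+\sqrt t\,s$, where $s$ is a semicircular tuple free from $Y$. Every pencil in $X$ is then described exactly by a Dyson equation with linear self-energy. Its bare operator is a pencil in $Y$, about which we have no explicit information, and its self-energy is not flat.

Regularity shows that a pencil in $Y$ with a square-integrable inverse is invertible. The imaginary part of the Dyson equation supplies such a square-integrability bound after a rescaling by two matrices. The rescaled pencils therefore stay in a \emph{compact} set of invertible pencils, for all values of all parameters. So the equation only involves one holomorphic function on one compact set, and o-minimality gives Theorem~\ref{thm:bands}.

At an ordinary energy the rescaling cannot degenerate. The equation then reduces to a scalar one, $\zeta=cu^k$, in the unstable direction. In \cite{AEK} the bound $k\le3$ comes from computing the coefficients of a cubic equation. Here it follows by counting the solutions with positive imaginary part.

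\section{Reduction to a Dyson equation with linear self-energy}

\subsection{The backward heat flow}

\begin{proposition}\label{pro:heat}
Let $X$ be analytic. There are $t>0$ and a self-adjoint tuple $Y$ in $\cM$ such that $X$ has the same joint distribution as $Y+\sqrt t\,s$, where $s$ is a standard semicircular tuple free from $Y$. If $X$ is regular, then so is $Y$.
\end{proposition}

\begin{proof}
Let $r_*=\max_i\|X_i\|<r_0<r_1$ with $\xi_i\in\cP_{r_1}$. All radii below lie in $[r_0,r_1]$. We give $\cP_r\hat\otimes\cP_r$ the corresponding weighted $\ell^1$ norm and the product $\#$. Matrices over this algebra are normed by summing the norms of the entries. When applied to a power series, $\tau$ means the trace of its value at $X$. Checking on words, we find
\begin{equation}\label{eq:cauchy}
\|\partial_jf\|_{r'}\le\frac{\|f\|_r}{r-r'}\quad(r'<r),\qquad
\|(\tau\otimes\id)\partial_jf\|_r,\ \|(\id\otimes\tau)\partial_jf\|_r\le\frac{\|f\|_r}{r-r_*}.
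\end{equation}
Hence the maps
\begin{equation}\label{eq:delta}
\delta_j(a\otimes b)=b\xi_ja-b\,(\tau\otimes\id)(\partial_ja)-(\id\otimes\tau)(\partial_jb)\,a
\end{equation}
are bounded from $\cP_r\hat\otimes\cP_r$ to $\cP_r$, uniformly in $r$. Applying \eqref{eq:SD} to $afb$ gives
\begin{equation}\label{eq:ibp}
\tau\otimes\tau(\partial_jf\#u)=\tau(f\,\delta_j(u)),\qquad f\in\cP_r,\quad u\in\cP_r\hat\otimes\cP_r .
\end{equation}

For a $d\times d$ matrix $U$ over $\cP_r\hat\otimes\cP_r$ with $\|U\|_r<1/2$, put $\chi_i(U)=\re\sum_j\delta_j\big((1+U)^{-1}_{ji}\big)$. The map $\chi$ is bounded and Lipschitz, uniformly in $r$. Write $\mathcal JF=(\partial_jF_i)_{i,j}$, and suppose that a self-adjoint $F\in\cP_r^d$ has $\mathcal JF=1+U$. The chain rule
\begin{equation}\label{eq:chain}
\partial_j(p\circ F)=\sum_i(\partial_ip)(F)\#\partial_jF_i
\end{equation}
and \eqref{eq:ibp} show that
\begin{equation}\label{eq:conjY}
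\tau\big(\chi_i(U)\,p(F)\big)=\tau\otimes\tau\big((\partial_ip)(F)\big),\qquad p\in\cP.
\end{equation}
Taking the real part in the definition of $\chi_i$ does no harm, because \eqref{eq:conjY} is invariant under taking adjoints.

By \eqref{eq:cauchy}, the map $\Phi=-\frac12\mathcal J\chi$ satisfies
\[ \|\Phi(U)-\Phi(U')\|_{r'}\le\frac{C\|U-U'\|_r}{r-r'},\qquad \|\Phi(0)\|_r\le\frac C{r_1-r}. \]
These are the hypotheses of the abstract Cauchy--Kovalevskaya theorem \cite{Nis}. It gives $t>0$ and a solution of $\dot U_\theta=\Phi(U_\theta)$, $U_0=0$, on $[0,t]$, which is $C^1$ in the norm $\|\cdot\|_{r_0}$ and has $\|U_\theta\|_{r_0}<1/2$. Set
\[ F_\theta=x-\frac12\int_0^\theta\chi(U_{\theta'})\,\dd\theta',\qquad Y_\theta=F_\theta(X). \]
Then $F_\theta$ is self-adjoint and $\mathcal JF_\theta=1+U_\theta$. By \eqref{eq:conjY},
\[ \frac{\dd}{\dd\theta}\tau(p(Y_\theta))=-\frac12\sum_i\tau\otimes\tau\big(\partial_i\mathcal D_ip(Y_\theta)\big). \]
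Put $Y=Y_t$. The moments of $Y+\sqrt{t-\theta}\,s$ obey the same system, which is the free heat equation with time reversed. The system is triangular in the degree of $p$, and the two solutions agree at $\theta=t$. Hence they agree at $\theta=0$.

Finally, \eqref{eq:chain} gives $\|\partial_j(p\circ F_t)(X)\|_\wedge\le C\sum_i\|\partial_ip(Y)\|_\wedge$. By truncating the series $p\circ F_t$, we see that the set \eqref{eq:regular} for $Y$ lies in the closure of a multiple of the set \eqref{eq:regular} for $X$.
\end{proof}

\subsection{Square-integrable inverses}

\begin{lemma}\label{lem:L2}
Let $Y$ be regular and let $L$ be a pencil. If $L(Y)R=1$ for some $R\in M_K(L^2)$, then $L(Y)$ has a bounded inverse.
\end{lemma}

\begin{proof}
In a finite von Neumann algebra, $R$ is also a left inverse of $L(Y)$ as an affiliated operator. Passing to $\left(\begin{smallmatrix}0&L\\L^*&0\end{smallmatrix}\right)$, we may assume that $L=B_0+\sum_iB_ix_i$ is self-adjoint. Let $G_z=(L(Y)-z)^{-1}$ and $\gamma(z)=\|G_z\|_2^2$ for $z\in\Hb$. Then $\gamma(\ii\eta)\le\gamma_0:=\|R\|_2^2$ for all $\eta>0$.

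We claim that $\|G_z^2\|_2$ is bounded on $D=\{z\in\Hb:\gamma(z)\le\gamma_0+1\}$. With matrix multiplication of the coefficients understood,
\[ \partial_i(G_z^2)=-G_z^2B_i\otimes G_z-G_zB_i\otimes G_z^2 . \]
Approximate $y\mapsto(y-z)^{-2}$ by polynomials, uniformly on a complex neighbourhood of an interval containing the spectrum. By Cauchy's formula, the difference quotients of the resulting polynomials in $L(Y)$ converge to this expression in $\|\cdot\|_\wedge$. So for $z\in D$ the entries of $G_z^2/\|G_z^2\|_2$ lie in a fixed compact subset of $L^2$. On the other hand, the $L^1$ norm of this normalized matrix is $\gamma(z)/\|G_z^2\|_2$. If the claim failed, a sequence of these matrices would converge in $L^2$ to a unit vector and in $L^1$ to zero. This is impossible.

On $D$ we now have $|\nabla\gamma(z)|\le2\|G_z\|_2\|G_z^2\|_2\le C$. Moving horizontally from $\ii\eta$, we obtain $\gamma(E+\ii\eta)\le\gamma_0+1$ for $|E|\le1/C$ and all $\eta>0$. Since $\Tr\E[\im G_z]=\gamma(z)\im z$, Stieltjes inversion shows that $(-1/C,1/C)$ does not meet the spectrum.
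\end{proof}

\subsection{The Dyson equation and its rescaling}

From here until the end of Section~\ref{sec:shape}, $X$ is analytic and regular. We identify it with $Y+\sqrt t\,s$. Fix $K$ and Hermitian $A_1,\dots,A_d\in M_K(\C)$. We write $A\cdot X=\sum_iA_i\otimes X_i$ and
\[ S[x]=t\sum_{i=1}^dA_ixA_i,\qquad \cA=M_K(W^*(Y)),\qquad \Lb=\{b\in M_K(\C):\im b<0\}. \]
For $b\in\Lb$ let $G=(b+A\cdot X)^{-1}$ and $m=m(b)=\E G$. Let $R$ be the conditional expectation of $G$ onto $\cA$. The operator $\sqrt t\,A\cdot s$ is $\cA$-valued semicircular with covariance $S\circ\E$. Hence \cite[Chapter~9]{MinS}
\begin{equation}\label{eq:dyson}
R=(\omega+A\cdot Y)^{-1},\qquad \omega=b-S[m],\qquad m=\E R .
\end{equation}
For $b=A_0-z$ this is \eqref{eq:dyson0} for $R$, with bare operator $A_0+A\cdot Y$ and self-energy $S\circ\E$. By \cite{HRS}, $R$ is the only solution with strictly positive imaginary part. Equivalently, $m(b)$ is the \emph{only} zero with $\im m>0$ of
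\begin{equation}\label{eq:F}
\cF(m,b)=m-\E\big[(b-S[m]+A\cdot Y)^{-1}\big].
\end{equation}
Taking imaginary parts in \eqref{eq:dyson} gives
\begin{equation}\label{eq:im}
\im m=\E[R^*(-\im b)R]+T[\im m],\qquad T[x]:=\E[R^*S[x]R].
\end{equation}
The same identity holds with $R$ and $R^*$ interchanged. In particular $T[\im m]\le\im m$, so the positive map $T$ has spectral radius at most one.

Let $\mathcal U$ be the open set of pencils of size $K$ that are invertible at $Y$. We define the positive definite matrices $g,g'$ and the pencil $\wt L$ by
\begin{equation}\label{eq:g}
g=(\im m)^{1/2},\qquad g'=\Big(\omega^*g^2\omega+\sum_iA_ig^2A_i\Big)^{-1/2},\qquad \wt L=g\Big(\omega+\sum_iA_ix_i\Big)g'.
\end{equation}

\begin{lemma}[Compactness after rescaling]\label{lem:scaling}
There is a compact set $\mathcal K\subset\mathcal U$, depending only on $Y$, $t$ and $K$, that contains $\wt L$ for all Hermitian $A_1,\dots,A_d$ and all $b\in\Lb$.
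\end{lemma}

\begin{proof}
The coefficients $\wt A_0=g\omega g'$ and $\wt A_i=gA_ig'$ of $\wt L$ satisfy $\sum_{i=0}^d\wt A_i^*\wt A_i=1$. The inverse of $\wt L(Y)$ is $\wt R=g'^{-1}Rg^{-1}$. By \eqref{eq:im},
\[ t\sum_{i\ge1}\|\wt A_i\wt R\|_2^2=\Tr\big(g^{-1}T[g^2]g^{-1}\big)\le K . \]
Since $\wt A_0\wt R=1-\sum_{i\ge1}(1\otimes Y_i)\wt A_i\wt R$, we get $\|\wt R\|_2^2=\sum_{i=0}^d\|\wt A_i\wt R\|_2^2\le C$, with $C$ depending only on $Y$, $t$ and $K$.

Let $\mathcal K$ be the set of pencils with $\sum_{i=0}^dB_i^*B_i=1$ whose value at $Y$ has a right inverse of squared $L^2$ norm at most $C$. This set is bounded. It is closed because balls in $L^2$ are weakly compact. By Lemma~\ref{lem:L2} it is contained in $\mathcal U$.
\end{proof}

\section{Subanalyticity and the structure of the density}

The \emph{globally subanalytic} sets form the smallest family of subsets of Euclidean spaces with the following properties. It contains the semialgebraic sets and the graphs of real-analytic functions restricted to compact cubes, and it is closed under products, Boolean operations and projections. For brevity we call these sets, and functions with such a graph, \emph{definable}. Anything specified from definable objects by a first-order formula, such as a pointwise limit, is definable. We use three facts \cite{vdD,vdDM}.
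\begin{enumerate}
\item[(O1)] A definable subset of $\R$ is a finite union of points and intervals.
\item[(O2)] The domain of a definable function has a finite decomposition into analytic cells on which the function is analytic. It can be chosen compatible with finitely many given definable sets. If the last variable is singled out and the others are fixed, each cell meets the resulting line in a point, an open interval or not at all.
\item[(O3)] A definable function of $\eta>0$ is given for small $\eta$ by a convergent Laurent series in some root $\eta^{1/k}$, with finitely many negative powers.
\end{enumerate}

\begin{proposition}\label{pro:definable}
For every $K$, the map $(b,A_1,\dots,A_d)\mapsto m$ is definable on $\Lb\times\{\text{Hermitian tuples}\}$.
\end{proposition}

\begin{proof}
The function $\mathfrak m(L)=\E[L(Y)^{-1}]$ is holomorphic on $\mathcal U$. Cover $\mathcal K$ by finitely many closed cubes inside $\mathcal U$, and let $\mathcal K'$ be their union. The restriction of $\mathfrak m$ to $\mathcal K'$ is definable. Consider the following condition on $(b,A,m)$: $\im m>0$, and there are $g,g'\in GL_K(\C)$ with
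\[ L':=g\Big(b-S[m]+\sum_iA_ix_i\Big)g'\in\mathcal K'\qquad\text{and}\qquad m=g'\,\mathfrak m(L')\,g . \]
This is a first-order condition. It holds for $m=m(b)$ by Lemma~\ref{lem:scaling}. Conversely it implies $\cF(m,b)=0$, and hence $m=m(b)$ by uniqueness.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bands}(i) and (ii)]
The self-adjoint $P$ of given size and bounded degree have linearizations $L=A_0+\sum_iA_ix_i$ of a fixed size that depend affinely on $P$ (Appendix~\ref{app:lin}). By the Schur complement formula, $\E[(P(X)-z)^{-1}]$ is the upper left block of
\begin{equation}\label{eq:schur}
\E\big[(L(X)-zJ)^{-1}\big]=\lim_{\eps\downarrow0}m(A_0-zJ-\ii\eps),\qquad z\in\Hb .
\end{equation}
It is therefore definable in $(P,z)$. So is the Stieltjes transform $s_\mu(z)$ of $\mu$, and so is
\[ \rho(E)=\frac1\pi\lim_{\eta\downarrow0}\im s_\mu(E+\ii\eta)\in[0,\infty]. \]
This limit exists everywhere by (O3). The absolutely continuous part of $\mu$ has density $\rho$. The singular part is carried by $\{\rho=\infty\}$, which is a Lebesgue null set and hence finite by (O1). Part (i) follows from (O2), applied to $\rho$ as a function of $(P,E)$ and to the sets $\{\rho=0\}$ and $\{\rho=\infty\}$. Part (ii) follows from (O3) and the integrability of $\rho$.
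\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:brown}]
The functions $u_\eta(\lambda)=\frac1{2n}\Tr\E\log(|P(X)-\lambda|^2+\eta^2)$ are subharmonic. As $\eta\downarrow0$ they decrease to the logarithmic potential $u$ of the Brown measure. Hence $\nabla u_\eta\to\nabla u$ in $L^1_{\rm loc}$. The gradient $\nabla u_\eta$ is given by traces of the off-diagonal blocks of the resolvent, at $\ii\eta$, of
\[ \begin{pmatrix}0&P(X)-\lambda\\(P(X)-\lambda)^*&0\end{pmatrix}. \]
By \eqref{eq:schur} it is definable in $(\lambda,\eta)$. So $\nabla u$ agrees almost everywhere with a definable function. By (O2), $u$ is real-analytic off finitely many points and analytic arcs. The Brown measure is $\frac1{2\pi}$ times the Laplacian of $u$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bands}(iii)]
Suppose that the bound fails at $E\in\supp\mu$. By (i) and (ii), $\mu([E-\eps,E+\eps])=O(\eps^{1+\alpha})$ for some $\alpha\in(1/2,1)$. Take a linearization $L$ and put $b_0=A_0-EJ$. We have
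\[ b_0+A\cdot X=W^*\diag\big(P(X)-E,\,L_{22}(X)\big)W \]
with $W$ and $L_{22}(X)$ invertible. So $b_0+A\cdot X$ is not invertible, and its spectral distribution gives mass $O(\eps^{1+\alpha})$ to $[-\eps,\eps]$. Along $b=b_0-\ii\eta$ it follows that
\[ \|G\|_2^2=O(\eta^{\alpha-1}),\qquad \Tr\im m=\eta\|G\|_2^2=O(\eta^\alpha),\qquad \|\partial_\eta m\|\le\|G\|_2^2 . \]
Thus $m=m_0+O(\eta^\alpha)$ and $\omega=\omega_0+O(\eta^\alpha)$ with Hermitian $m_0$ and $\omega_0$.

The quantities in \eqref{eq:g} are definable functions of $\eta$, so they have expansions as in (O3). The pencil $\wt L$ converges to a point of $\mathcal K\subset\mathcal U$. Hence $R=g'\wt L(Y)^{-1}g$ is a norm convergent Laurent series in a root of $\eta$, with coefficients in $\cA$. Its leading term determines the order of magnitude of both $\|R\|$ and $\|R\|_2$. Therefore
\[ \|R\|\le C\|R\|_2\le C\|G\|_2=O(\eta^{(\alpha-1)/2}),\qquad \|R\|\,\|\omega-\omega_0\|=O(\eta^{(3\alpha-1)/2})\to0 . \]
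By a Neumann series, $R_0=(\omega_0+A\cdot Y)^{-1}$ exists, and $R=R_0+O(\eta^\alpha)$. With $T_0[x]=\E[R_0S[x]R_0]$, equation \eqref{eq:im} becomes
\[ \im m-T_0[\im m]=\eta\,\E[R_0^2]+O(\eta^{2\alpha}). \]
Since $2\alpha>1$, the right-hand side is positive definite for small $\eta$. As $\im m>0$, the spectral radius of $T_0$ is less than one. The same equation then gives $\im m=O(\eta)$, so $\|G\|_2$ stays bounded as $\eta\downarrow0$. By Lemma~\ref{lem:L2}, applied to $X$ and a weak limit of $G$, the operator $b_0+A\cdot X$ is invertible. This is a contradiction.
\end{proof}

\section{The stability operator at an ordinary energy}

Let $E$ be ordinary. Choose a linearization $L=A_0+\sum_iA_ix_i$ such that $b_0+\sum_iA_ix_i$ is irreducible, where $b_0=A_0-EJ$. The matrices $A_1,\dots,A_d$ have no common null vector. For $K=1$ this is part of the definition, and for $K\ge2$ such a vector would span a subspace $U$ that violates irreducibility.

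\begin{lemma}[Boundedness]\label{lem:bounded}
The norm $\|R\|$ is bounded for $b\in\Lb$ in a neighbourhood of $b_0$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:scaling}, $\wt R$ and $\wt m=\E\wt R$ are bounded in norm. Since $R=g'\wt Rg$, it suffices to bound $\|g\|\|g'\|$. The matrices $gA_ig'$ are bounded, and so are
\begin{equation}\label{eq:bounded}
gbg'=\wt A_0+t\sum_{i\ge1}\wt A_i\wt m\wt A_i\qquad\text{and}\qquad \Tr(mS[m])=t\sum_{i\ge1}\Tr(\wt m\wt A_i\wt m\wt A_i).
\end{equation}

Let $\Det x=\exp(\Tr\E\log|x|)$ be the Fuglede--Kadison determinant. It is multiplicative, and $\dd\log\Det x=\re\Tr\E[x^{-1}\dd x]$ on invertible elements. We have
\[ \log\Det(b+A\cdot X)-\log\Det(\omega+A\cdot Y)=\tfrac12\re\Tr(mS[m]). \]
Indeed, both sides have differential $\re\Tr(mS[\dd m])$ in $b$, and both tend to zero along $b-\ii y$ as $y\to\infty$. Hence $\Det(\omega+A\cdot Y)\le C$. Since $\Det\wt L(Y)\ge\|\wt R\|^{-K}$, we conclude that
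\begin{equation}\label{eq:det}
\det g\,\det g'\ge c>0 .
\end{equation}

For $K=1$ the bound on $gA_ig'$ already suffices, so let $K\ge2$. Let $g_1\ge\dots\ge g_K$ and $g'_1\ge\dots\ge g'_K$ be the eigenvalues of $g$ and $g'$. For $1\le j<K$, let $\Pi$ project onto the first $j$ eigenvectors of $g$, and let $\Pi'$ project onto the first $K-j$ eigenvectors of $g'$. By irreducibility, $\Pi B\Pi'\neq0$ for some $B\in\{b_0,A_1,\dots,A_d\}$. By compactness of the Grassmannians, $\|\Pi B\Pi'\|\ge c$ for some $B\in\{b,A_1,\dots,A_d\}$, uniformly for $b$ near $b_0$. Since $\|gBg'\|\ge g_jg'_{K-j}\|\Pi B\Pi'\|$, this gives
\[ g_j\,g'_{K-j}\le C,\qquad 1\le j<K. \]
By monotonicity, all $K$ products $g_jg'_{K+1-j}$ are bounded from above. By \eqref{eq:det} they are also bounded from below. Hence $g_j/g_{j+1}=g_jg'_{K-j}/(g_{j+1}g'_{K-j})\le C$. It follows that $g_1g_1'\le Cg_Kg_1'\le C'$.
\end{proof}

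By Lemma~\ref{lem:bounded} and (O3), $m(b_0-\ii\eta)$ has a limit $m_0$ as $\eta\downarrow0$. Put $\omega_0=b_0-S[m_0]$. Then $R_0=(\omega_0+A\cdot Y)^{-1}$ exists and $m_0=\E R_0$. The map $T_0[x]=\E[R_0^*S[x]R_0]$ has spectral radius at most one, and \eqref{eq:im} gives
\begin{equation}\label{eq:im0}
\im m_0=\E[R_0^*S[\im m_0]R_0]=\E[R_0S[\im m_0]R_0^*].
\end{equation}
Expand $R_0=\sum_kR_k\otimes e_k$ with finitely many orthonormal $e_k\in L^2$. Then $T_0[x]=t\sum_{i,k}(A_iR_k)^*x(A_iR_k)$.

\begin{lemma}[Irreducibility]\label{lem:irred}
The matrices $A_iR_k$ have no common invariant subspace other than $0$ and $\C^K$.
\end{lemma}

\begin{proof}
Let $U$ be invariant and put $U'=\sum_kR_kU$, so that $A_iU'\subset U$. The injective operator $R_0$ maps $U\otimes L^2$ into $U'\otimes L^2$. Comparing von Neumann dimensions gives $\dim U'\ge\dim U$. The identity $\omega_0R_0=1-\sum_i(1\otimes Y_i)A_iR_0$ gives $\omega_0U'\subset U$. Also $m_0U\subset U'$. Hence $b_0=\omega_0+t\sum_iA_im_0A_i$ maps $U'$ into $U$. If $0\ne U\ne\C^K$, then any subspace of $U'$ of dimension $\dim U$ violates the irreducibility of the pencil.
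\end{proof}

We can now use the Perron--Frobenius theorem for irreducible positive maps \cite{EHK}. The spectral radius of $T_0$ is an algebraically simple eigenvalue, with positive definite left and right eigenvectors. Every positive semidefinite eigenvector is a multiple of the right one. By \eqref{eq:im0}, either $\im m_0>0$ or $\im m_0=0$.

The function $\cF$ from \eqref{eq:F} is holomorphic near $(m_0,b_0)$. Its derivative in $m$ at this point is the \emph{stability operator}
\[ \mathcal B[x]=x-\E[R_0S[x]R_0]. \]

\begin{lemma}[Stability in the bulk]\label{lem:bulk}
If $v:=\im m_0>0$, then $\mathcal B$ is invertible.
\end{lemma}

\begin{proof}
By \eqref{eq:im0}, the columns
\[ W_1=\big(\sqrt t\,v^{1/2}A_iR_0v^{-1/2}\big)_{i=1}^d,\qquad W_2=\big(\sqrt t\,v^{1/2}A_iR_0^*v^{-1/2}\big)_{i=1}^d \]
are isometries from $\C^K$ to $(\C^K\otimes L^2)^d$. Suppose that $\mathcal B[v^{1/2}yv^{1/2}]=0$ with $\|y\|=1$. This means $y=W_2^*yW_1$. For $u$ in $U=\ker(1-y^*y)\neq0$ we get
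\[ \|u\|=\|W_2^*yW_1u\|\le\|yW_1u\|\le\|u\|. \]
Equality forces $W_1u\in(U\otimes L^2)^d$ and $yW_1u=W_2yu$. By Lemma~\ref{lem:irred}, $U=\C^K$. So $c=v^{-1/2}yv^{1/2}$ is invertible and $cA_iR_0=A_iR_0^*c$ for all $i$.

Put $c'=(\sum_iA_i^2)^{-1}\sum_iA_icA_i$. Then $R_0^*c=c'R_0$, and therefore
\[ cA_i=A_ic',\qquad c\,\omega_0=\omega_0^*c',\qquad m_0^*c=c'm_0 . \]
These relations give $cb_0=(\omega_0^*+S[m_0^*])c'=b_0c'$.

Let $\lambda$ be an eigenvalue of $c'$. All coefficients of the pencil map the kernel and the range of $c'-\lambda$ into the kernel and the range of $c-\lambda$, respectively. If $c'\ne\lambda$, irreducibility would increase both dimensions strictly. This is impossible, since both pairs of dimensions sum to $K$. Hence $c'=\lambda$. Then $c=\lambda\neq0$, because the ranges of the $A_i$ span $\C^K$. We conclude that $\omega_0=\omega_0^*$, which contradicts $\im\omega_0=-S[v]\ne0$.
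\end{proof}

\section{Shape analysis -- Proof of Theorem \ref{thm:shape}}\label{sec:shape}

For $\zeta\in\Hb$ let $M(\zeta)=\E[(L(X)-(E+\zeta)J)^{-1}]$. Then $\im M\ge0$ and $s_\mu(E+\zeta)=n^{-1}\Tr(JM(\zeta))$.

We begin with a continuity remark. Suppose that $m_0$ is an isolated zero of $\cF(\cdot,b_0)$, and take a small sphere around $m_0$. For $b$ close to $b_0$, the function $\cF(\cdot,b)$ has no zero on this sphere. The part of $\Lb$ in a ball around $b_0$ is connected, $m$ is continuous on it, and $m(b_0-\ii\eta)\to m_0$. Hence $m(b)\to m_0$ as $b\to b_0$ in $\Lb$. By \eqref{eq:schur}, for small $\zeta\in\Hb$,
\begin{equation}\label{eq:M}
\cF(M(\zeta),b_0-\zeta J)=0,\qquad\text{and}\qquad M(\zeta)\to m_0\quad\text{as }\zeta\to0 .
\end{equation}

\emph{The stable case.} If $\mathcal B$ is invertible, then \eqref{eq:M} applies, and $M$ extends holomorphically to a neighbourhood of $0$ by the implicit function theorem. If $\im m_0>0$, this is the bulk case. If $\im m_0=0$, the symmetry $\cF(m^*,b^*)=\cF(m,b)^*$ shows that $M$ is Hermitian on the real axis. This contradicts $E\in\supp\mu$.

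\emph{The unstable case.} If $\mathcal B$ is not invertible, then $\im m_0=0$ by Lemma~\ref{lem:bulk}. So $R_0=R_0^*$ and $\mathcal B=1-T_0$, and the spectral radius of $T_0$ equals one. Let $\beta>0$ and $\ell>0$ be its right and left Perron--Frobenius eigenvectors, normalized by $\Tr(\ell\beta)=1$. We consider the two lines
\[ b=b_0-\zeta J',\qquad J'\in\{1,J\}, \]
and write $m=m_0+w\beta+y$ with $\Tr(\ell y)=0$. The operator $\mathcal B$ is invertible on the hyperplane $\{\Tr(\ell\,\cdot)=0\}$. So the component of $\cF=0$ in this hyperplane determines a holomorphic function $y=y(w,\zeta)=O(|w|^2+|\zeta|)$, which is Hermitian for real arguments. The remaining equation is $\phi(w,\zeta):=\Tr(\ell\cF)=0$, and
\[ \phi(w,\zeta)=\phi(w,0)-\kappa\zeta\big(1+O(|w|+|\zeta|)\big),\qquad \kappa=\Tr\big(\ell\,\E[R_0J'R_0]\big)>0 . \]
The function $\phi(w,0)=O(w^2)$ has real Taylor coefficients and does not depend on $J'$. It does not vanish identically. Otherwise there would be no solution near $m_0$ for $J'=1$ and $\zeta=\ii\eta$, whereas $m(b_0-\ii\eta)$ is such a solution. Thus
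\[ \phi(w,0)=\sigma w^k+O(w^{k+1})\qquad\text{with}\quad \sigma\in\R\setminus\{0\},\quad k\ge2 . \]
In particular $m_0$ is an isolated zero, and \eqref{eq:M} holds. After a real-analytic change of variable $u=w+O(w^2)$, the solutions near $(m_0,0)$ are exactly
\begin{equation}\label{eq:normal}
\zeta=\frac\sigma\kappa\,u^k,\qquad m=m_0+u\beta+\sum_{j\ge2}u^j\beta_j,
\end{equation}
with Hermitian matrices $\beta_j$.

Take $J'=1$ and $\zeta=\ii\eta$ with $\eta>0$ small. None of the $k$ roots $u$ in \eqref{eq:normal} is real. Each root in $\Hb$ gives a different solution with $\im m=(\im u)\beta+O(|u|^2)>0$. By the uniqueness stated before \eqref{eq:F}, at most one root lies in $\Hb$. For $k\ge4$ there are at least two such roots, and the same is true for $k=3$ and $\sigma>0$. Therefore
\[ k=2,\qquad\text{or}\qquad k=3\ \text{ and }\ \sigma<0 . \]

Now take $J'=J$. By \eqref{eq:M} and continuity, $M(\zeta)$ is given by \eqref{eq:normal} with one fixed branch $u=(\kappa\zeta/\sigma)^{1/k}$. Since $\im M\ge0$, it is the unique branch that lies in $\Hb$ at $\zeta=\ii\eta$. So $M$ extends continuously to small real $\zeta=\eps$, and $\rho(E+\eps)=\Tr(J\im M(\eps))/(\pi n)$.

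For $k=2$, the variable $u$ is real if $\sigma\eps\ge0$, and $u=\ii|\kappa\eps/\sigma|^{1/2}$ otherwise. In the second case only the odd powers of $u$ contribute to $\im M$. This is the edge case. For $k=3$ we have $\arg u\in\{\pi/3,2\pi/3\}$ on the real axis, so
\[ \im M(\eps)=\frac{\sqrt3}2\Big|\frac{\kappa\eps}\sigma\Big|^{1/3}\beta+O(|\eps|^{2/3}). \]
This is the cusp case. In both cases the leading coefficient of $\rho$ is positive because $\Tr(J\beta)>0$. \qed

\section{Regular tuples -- Proof of Theorem \ref{thm:examples}}\label{sec:examples}

\subsection{Convex potentials}

Analyticity is clear. By \eqref{eq:ibp}, the gradient $\partial=(\partial_i)_i$ is well defined and closable on the polynomials in $X$, with $\partial_i^*(a\otimes b)=\delta_i(b\otimes a)$; see also \cite{Voi}. Let $\Delta=\partial^*\bar\partial$ be the free Laplacian. We show that $\Delta$ has compact resolvent, which implies regularity.

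\emph{Step 1: polynomials are a core.} On words we have
\begin{equation}\label{eq:Lap}
\Delta w=\sum_i\Big(\sum_{w=ax_ib}a\xi_ib-2\sum_{w=ax_icx_ib}\tau(c)\,ab\Big).
\end{equation}
Fix $r_0>\max_i\|X_i\|$. By \eqref{eq:cauchy} and the boundedness of $\delta_i$, we have $\|\Delta p\|_{r'}\le C\|p\|_r/(r-r')$ for $r_0\le r'<r\le r_0+1$. Iterating gives $\|\Delta^kp\|_2\le(Ck)^k\|p\|_{r_0+1}$. So polynomials are analytic vectors, and they form a core by Nelson's theorem.

\emph{Step 2: the Bochner inequality.} Put $\Delta^\otimes=\Delta\otimes1+1\otimes\Delta$. Differentiating \eqref{eq:Lap} gives Dabrowski's formula \cite{Dab}
\[ \partial_j\Delta p=\Delta^\otimes\partial_jp+\sum_i\partial_ip\,\#\,\partial_j\xi_i . \]
Identify $a\otimes b$ with the operator $f\mapsto\tau(af)b$ on $L^2$. This is an isometry onto the Hilbert--Schmidt operators. If $u_i$ denotes the finite rank operator corresponding to $\partial_ip$, then
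\[ \sum_{i,j}\langle\partial_jp,\partial_ip\#\partial_j\xi_i\rangle=\sum_{i,j}\Tr\big(u_i\,(\partial_j\mathcal D_iV(X)\#u_j^*)\big), \]
where $X$ acts by left multiplication. The right-hand side does not change if we compress $X$ to the space of polynomials of a sufficiently large degree. It is then the Hessian of $\Tr V$ at a tuple of Hermitian matrices, evaluated on $(u,u^*)$. This is the sum of its values on $(\re u,\re u)$ and $(\im u,\im u)$, which are nonnegative by convexity. Hence
\begin{equation}\label{eq:bochner}
\|\Delta f\|_2^2\ge\big\|(\Delta^\otimes)^{1/2}\bar\partial f\big\|_2^2
\end{equation}
for polynomials $f$. By Step 1 this extends to all $f$ in the domain of $\Delta$.

\emph{Step 3: there is no essential spectrum.} Voiculescu's telescoping identity
\begin{equation}\label{eq:tele}
f\otimes1-1\otimes f=\sum_i\partial_if\,\#\,(X_i\otimes1-1\otimes X_i)
\end{equation}
extends to the domain of $\bar\partial$. It shows that $\Delta\ge\lambda_1>0$ on $L^2_0=L^2\ominus\C1$. Suppose that the essential spectrum of $\Delta$ is not empty, and let $\lambda\ge\lambda_1$ be its minimum. Take unit vectors $f_n\rightharpoonup0$ with $(\Delta-\lambda)f_n\to0$. Then $\theta_n=\bar\partial f_n\rightharpoonup0$ and $\|\theta_n\|_2^2\to\lambda$. By \eqref{eq:bochner},
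\[ \limsup_n\,\langle\theta_n,(\Delta^\otimes-\lambda)\theta_n\rangle\le0 . \]

The operator $\Delta^\otimes$ is reduced by the four subspaces $\C(1\otimes1)$, $1\otimes L^2_0$, $L_0^2\otimes1$ and $L^2_0\otimes L^2_0$. Its essential spectrum is bounded below by $\lambda$ on the middle two, and by $\lambda+\lambda_1$ on the last. A bounded weakly null sequence asymptotically carries no mass below the essential spectrum. So the components of $\theta_n$ in the first and the last subspace tend to zero in norm. That is,
\[ \bar\partial_if_n=1\otimes v_{in}+v'_{in}\otimes1+o(1),\qquad v_{in},v'_{in}\rightharpoonup0 . \]
Insert this into \eqref{eq:tele} and apply $\tau(\xi_j\,\cdot)\otimes\id$. By \eqref{eq:SD} we have $\tau(\xi_j)=0$ and $\tau(\xi_jX_i)=\delta_{ij}$. The left-hand side becomes $\tau(\xi_jf_n)1\to0$, and the right-hand side becomes $v_{jn}+o(1)$. Thus $v_{jn}\to0$ in norm. Applying $\id\otimes\tau(\xi_j\,\cdot)$ instead gives $v'_{jn}\to0$. Hence $\lambda=0$, a contradiction. \qed

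\subsection{$q$-Gaussian tuples}

The $q$-Gaussian tuple has moments
\[ \tau(X_{i_1}\cdots X_{i_k})=\sum_\pi q^{\mathrm{cr}(\pi)}, \]
where $\pi$ runs over the pairings that match equal indices and $\mathrm{cr}(\pi)$ counts crossings. Miyagawa and Speicher \cite[Sections 4 and 6]{MS} proved that \eqref{eq:SD} holds with power series $\xi_i$ of infinite radius of convergence, for all $|q|<1$. So $X$ is analytic.

Let $\Pi_k$ be the projection onto the $k$-th level of the $q$-Fock space $L^2$. The number operator $\mathcal N=\sum_kk\Pi_k$ has compact resolvent. Bo\.zejko's inequality \cite{Boz} states that $\|f\|\le C(k+1)\|f\|_2$ for $f$ in the range of $\Pi_k$. By duality, $\|\Pi_kf\|_2\le C(k+1)\|f\|_1$ for all $f\in\cM$.

Extend $X$ to a $q$-Gaussian $2d$-tuple $(X,X')$. For polynomials $a,b$ in $X$, each line of a pairing that joins $a^*a$ to $bb^*$ crosses the line joining the two copies of $X_i'$. Hence
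\[ \|aX_i'b\|_2^2=\tau(X_i'\,a^*a\,X_i'\,bb^*)=\sum_kq^k\,\tau\big(\Pi_k(a^*a)\,bb^*\big)\le C^2\sum_k|q|^k(k+1)^2\,\|a\|_2^2\|b\|_2^2 . \]
It follows that $\|u\#X_i'\|_2\le C_q\|u\|_\wedge$.

Put $X^\theta=X\cos\theta+X'\sin\theta$. Second quantization \cite{BKS} gives
\[ \|p(X^\theta)-p(X)\|_2^2=2\big\langle p(X),\big(1-(\cos\theta)^{\mathcal N}\big)p(X)\big\rangle . \]
Dividing by $\theta^2$ and letting $\theta\to0$, we obtain
\[ \|\mathcal N^{1/2}p(X)\|_2=\Big\|\sum_i\partial_ip(X)\#X_i'\Big\|_2\le C_q\sum_i\|\partial_ip(X)\|_\wedge . \]
So the set \eqref{eq:regular} is relatively compact. \qed

\appendix

\section{Linearizations}\label{app:lin}

Let $P=P^*\in M_n(\cP)$ have degree at most $D$. The column of all words of length at most $D$, tensored with $1_n$, equals $Q^{-1}e$ for a unipotent pencil $Q$ and a constant block column $e$. This just encodes the recursion $x_iw=x_i\cdot w$. Thus $P=cQ^{-1}e$, where $c$ is the row of coefficients of $P$. The pencil
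\[ \begin{pmatrix}0&c/2&e^*\\c^*/2&0&-Q^*\\e&-Q&0\end{pmatrix} \]
is a linearization of $P$. Its size depends only on $n$, $d$ and $D$, and it is affine in $P$.

\begin{proof}[Proof of Lemma~\ref{lem:ordinary}]
We first note a property of pencils that are invertible over $\cP$. Such a pencil has the form $B_0(1-\sum_iZ_ix_i)$ with $B_0$ invertible. Since its inverse is a polynomial, all long words in the $Z_i$ vanish. Hence its linear coefficients have a common right null vector and a common left null vector.

Take a linearization $L=A_0+\sum_iA_ix_i$ of $p$ of minimal size, and view it as a $\cP$-valued Hermitian form on $\C e\oplus H$. The Schur complement in \eqref{eq:lin} does not change if we change the basis of $H$ or add a vector of $H$ to $e$. We claim that $N=\bigcap_{i\ge1}\ker A_i$ is zero.

Suppose that $0\ne u\in N\cap H$. The functional $f=L(u,\cdot)$ is constant. It does not vanish on $H$, because $L_{22}$ is invertible. There are two cases.
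\begin{itemize}
\item If $f(u)\ne0$, choose $e$ and all basis vectors other than $u$ in $\ker f$. Then $u$ decouples and can be deleted.
\item If $f(u)=0$, choose a basis of $H$ containing $u$ and a vector $w$ with $f(w)=1$. Choose $e$ and all other basis vectors in $\ker f$. The block on $(w,u)$ is $\left(\begin{smallmatrix}*&1\\1&0\end{smallmatrix}\right)$. Its inverse has zero $(w,w)$ entry, and $u$ is coupled only to $w$. So taking the Schur complement of this block simply deletes $u$ and $w$.
\end{itemize}
Both cases contradict minimality. Hence $N\cap H=0$.

If $N\ne0$, we may therefore assume that $e\in N$. Then $L_{11}$ and $L_{12}$ are constant, and $H\ne0$ because $p$ is not constant. A common null vector of the linear coefficients of $L_{22}$ now lies in $N\cap H$, a contradiction. This proves the claim.

Suppose finally that $L-EJ$ is not irreducible. After multiplication by constant invertible matrices, it takes the form
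\[ \begin{pmatrix}L_1&L'\\0&L_2\end{pmatrix}=\begin{pmatrix}1&0\\0&L_2\end{pmatrix}\begin{pmatrix}1&L'\\0&1\end{pmatrix}\begin{pmatrix}L_1&0\\0&1\end{pmatrix} \]
with nonempty square blocks $L_1$ and $L_2$. On the other hand, $L-EJ$ equals $\diag(p-E,1)$ up to factors that are invertible over $\cP$. By Cohn's factorization theory \cite[Section~3.2]{Cohn}, see also \cite[Section~2]{HKV}, such a matrix is a product of two non-invertible square matrices only if $p-E$ factors. So $L_1$ or $L_2$ is invertible. Then the $A_i$ have a common right or left null vector. Since they are Hermitian, this contradicts $N=0$.
\end{proof}

\end{document}
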